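\documentclass{scrartcl}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}

\title{Saturation Irregularities for a Single Forbidden Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{question}{Question}
\newtheorem*{thmA}{Theorem \ref{thm:graphs}}
\newtheorem*{thmB}{Theorem \ref{thm:hypergraphs}}
\newtheorem*{thmC}{Theorem \ref{thm:three}}

\theoremstyle{remark}
\newtheorem{claim}{Claim}[theorem]

\newcommand{\family}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sat}{sat}

\begin{document}
\maketitle

\begin{abstract}
For an $r$-graph $F$, let $\sat(F,n)$ be the least number of edges in a maximal $F$-free $r$-graph on $n$ vertices. For every $r\ge2$ we construct a single $r$-graph $F$ for which $\sat(F,n)/n^{r-1}$ has no limit. This disproves a conjecture of Tuza for graphs and its extension by Pikhurko to every uniformity. We also show that, for $r\ge 3$, forbidding three $r$-graphs is enough to make the saturation number oscillate between $O(n)$ and $\Omega(n^{r-1})$.
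\end{abstract}

\section{Introduction}

An \emph{$r$-graph} $G$ consists of a vertex set $V(G)$ and a set of $r$-subsets of $V(G)$ called edges. We write $e(G)$ for the number of edges and $K_k^{(r)}$ for the complete $r$-graph on $k$ vertices. Given a family $\family$ of $r$-graphs, we call $G$ \emph{$\family$-saturated} if no member of $\family$ is a subgraph of $G$, while one appears whenever a new edge is added. The \emph{saturation number} is
\[\sat(\family,n)=\min\{e(G): |V(G)|=n \text{ and $G$ is $\family$-saturated}\}.\]
When $\family=\{F\}$ we write $F$ in place of $\family$.

The saturation number of a finite family is $O(n^{r-1})$. This is due to K\'aszonyi and Tuza \cite{KT86} for graphs and to Pikhurko \cite{Pik99} in general. The two conjectures below, from \cite{Tuz88} and \cite{Pik99}, predict that it grows regularly when only one graph is forbidden.

\begin{conjecture}[Tuza]\label{conj:tuza}
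If $F$ is a graph, then $\sat(F,n)/n$ converges.
\end{conjecture}

\begin{conjecture}[Pikhurko]\label{conj:pikhurko}
If $F$ is an $r$-graph, then $\sat(F,n)/n^{r-1}$ converges.
\end{conjecture}

Conjecture \ref{conj:tuza} holds when $\liminf \sat(F,n)/n<1$. This was stated by Truszczy\'nski and Tuza \cite{TT91}, and Calbet and Freschi \cite{CF26} gave a corrected proof. The evidence against the conjectures has come from families. Pikhurko \cite{Pik04} found four graphs whose joint saturation number violates the conclusion of Conjecture \ref{conj:tuza}, Chakraborti and Loh \cite{CL20} reduced the number to three, and many more families are given in \cite{CF26}. For every $r$, Behague \cite{Beh18} found a finite family of $r$-graphs whose saturation number is $O(n)$ when $n$ is a multiple of some constant $k$, and $\Omega(n^{r-1})$ otherwise. The size of this family grows with $r$. For $r\geq 3$ she also gave a family of four $r$-graphs for which the two bounds are $O(n^{r-2})$ and $\Omega(n^{r-1})$.

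Our main result is that one forbidden graph suffices, so that both conjectures are false. We treat graphs in Section \ref{sec:graphs}.

\begin{thmA}
There is a connected graph $F$ on $504$ vertices such that, for large $n$,
\begin{align*}
\sat(F,n)&=\left(\tfrac{139}{2}+o(1)\right)n &&\text{if } n\equiv16 \pmod{108},\\
\sat(F,n)&>\left(\tfrac{139}{2}+\tfrac1{300}\right)n &&\text{otherwise.}
\end{align*}
In particular, $\sat(F,n)/n$ does not converge.
\end{thmA}

Higher uniformities need a different construction, which is given in Section \ref{sec:hypergraphs}.

\begin{thmB}
Let $r\ge3$, $k=4r$ and $c=r+(r-1)(k-1)/2$. There are an $r$-graph $F$ and a constant $\eps>0$ such that, for large $n$,
\begin{align*}
\sat(F,n)&=(c+o(1))\tbinom{n}{r-1} &&\text{if } n\equiv r \pmod{k},\\
\sat(F,n)&>(c+\eps)\tbinom{n}{r-1} &&\text{otherwise.}
\end{align*}
In particular, $\sat(F,n)/n^{r-1}$ does not converge.
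\end{thmB}

The divisibility obstruction in these theorems is the one used by Pikhurko \cite{Pik04} and Behague \cite{Beh18}. One forbidden graph, made of cliques joined by a bridge edge, forces every vertex into a $k$-clique, and other forbidden graphs prevent two $k$-cliques from overlapping. What is new is that a single $F$ does both jobs. We arrange that every sufficiently sparse $F$-saturated graph has a small set $S$ of dominating vertices. Different parts of $F$ can be embedded in $S$, and each choice forbids a different graph outside $S$.

Dominating vertices have been used to build saturated graphs since \cite{KT86}. To force them to appear we use a weighting which, for graphs, is essentially that of Cameron and Puleo \cite{CP22}. We then pass from a few typical vertices to all vertices, in the manner of the stability argument for $K_s$-saturated graphs in \cite{CL20}. All proofs below are self-contained.

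In Theorems \ref{thm:graphs} and \ref{thm:hypergraphs} the oscillation is by a constant factor. Behague \cite{Beh18} asked whether the full gap between $O(n)$ and $\Omega(n^{r-1})$ can be kept with a smaller family. In Section \ref{sec:three} we show that three graphs are enough.

\begin{thmC}
For every $r\ge3$ there is a family $\family$ of three $r$-graphs such that
\[\sat(\family,n)=\begin{cases}O(n)&\text{if } r^2\mid n,\\ \Omega(n^{r-1})&\text{if } r^2\nmid n.\end{cases}\]
\end{thmC}

We do not know whether one $r$-graph can achieve this gap. This and other questions are collected in Section \ref{sec:problems}.

\section{A Counterexample for Graphs}\label{sec:graphs}

\begin{theorem}\label{thm:graphs}
There is a connected graph $F$ on $504$ vertices such that, for large $n$,
\begin{align*}
\sat(F,n)&=\left(\tfrac{139}{2}+o(1)\right)n &&\text{if } n\equiv16 \pmod{108},\\
\sat(F,n)&>\left(\tfrac{139}{2}+\tfrac1{300}\right)n &&\text{otherwise.}
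\end{align*}
In particular, $\sat(F,n)/n$ does not converge.
\end{theorem}

\begin{proof}
Start with vertex-disjoint copies of the following four graphs.
\begin{itemize}
\item $P_1$ and $P_2$ are copies of $K_{108}$. In $P_i$ choose a set $Y_i$ of $4$ vertices, and a vertex $v_i\in Y_i$.
\item $B_1$ is the union of a $K_{108}$ and a $K_{72}$ with exactly one common vertex. Choose a set $Q_1$ of $8$ vertices of the $K_{108}$, including the common vertex.
\item $B_2$ is the union of two copies of $K_{72}$ with exactly $35$ common vertices. Choose a set $Q_2$ of $8$ of the common vertices.
\end{itemize}
Put $X=Q_1\cup Q_2$, $Y=Y_1\cup Y_2$ and $Z=X\cup Y$. To obtain $F$, add the edge $v_1v_2$, called the \emph{bridge}, and all edges joining two different sets among $Q_1$, $Q_2$ and $Y$. Then $F$ is connected and has $216+179+109=504$ vertices.

Write $\lambda(ab)$ for the number of common neighbours of $a$ and $b$ in $F$. We will use four properties of $F$.
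\begin{enumerate}[(a)]
\item The common neighbourhood of $v_1$ and $v_2$ is the $16$-clique $X$, and $d_F(v_i)=124$. Every edge $ab$ other than the bridge has $\lambda(ab)\ge18$ and $d_F(a)+\lambda(ab)\ge141$, whichever end is called $a$.
\item Deleting $X$ and the bridge leaves five components, each with at most $108$ vertices.
\item For $i=1,2$, deleting the $16$ vertices of $Z\setminus Q_i$ leaves $B_i$ and at most four other components. Each of the others has at most $108$ vertices.
\item Deleting any set of at most $16$ vertices leaves a component with more than $108$ vertices.
\end{enumerate}
For (a), an edge inside one of the four initial graphs lies in a $K_{72}$, so it has $\lambda(ab)\ge70$ and $d_F(a)\ge71$. The remaining edges have both ends in $Z$, where all degrees are at least $123$. An edge from $X$ to $Y$ has $\lambda(ab)=15+3$, and an edge from $Q_1$ to $Q_2$ has $\lambda(ab)=14+8$. Properties (b) and (c) can be read off from the definition.

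For (d), let $\Sigma$ be the deleted set. If $\Sigma=X$, then $P_1\cup P_2$ survives and is connected. Otherwise some $x\in Q_i$ survives. If $\Sigma=Z\setminus Q_i$, then all of $B_i$ survives, and it has at least $109$ vertices. If not, then $x$ has a surviving neighbour $y\in Z\setminus Q_i$. As $x$ and $y$ lie in disjoint copies of $K_{72}$, their component has at least $144-16>108$ vertices.

We begin with the upper bound. Let $n=16+108m$ with $m\ge5$, and let $H$ consist of a $K_{16}$ joined completely to $m$ disjoint copies of $K_{108}$. By (d), $H$ is $F$-free. A missing edge of $H$ joins two copies of $K_{108}$. Once it is added, we can embed $F$ by sending $X$ to the $K_{16}$, the bridge to the new edge, and the components in (b) to different copies of $K_{108}$. Hence
\[\sat(F,n)\le e(H)=\tbinom{16}{2}+\tfrac{139}{2}(n-16)\le\tfrac{139}{2}n.\]

Now let $n$ be any large integer, and suppose that $G$ is an $F$-saturated graph on $n$ vertices with $e(G)\le(\frac{139}2+\frac1{300})n$. We make two claims.

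\begin{claim}\label{claim:graph-structure}
We have $e(G)\ge(\frac{139}{2}-o(1))n$. Moreover, there are disjoint vertex sets $S,T_1,\dots,T_4$, with $|S|=16$ and $|T_j|=108$, such that every $w\in T_j$ has neighbourhood $(S\cup T_j)\setminus\{w\}$.
\end{claim}

\begin{claim}\label{claim:graph-partition}
The set $V(G)\setminus S$ can be partitioned into $108$-cliques.
\end{claim}

Claim \ref{claim:graph-structure} matches the upper bound, and Claim \ref{claim:graph-partition} shows that $G$ can exist only if $n\equiv16\pmod{108}$. So the theorem follows from the two claims.

\begin{proof}[Proof of Claim \ref{claim:graph-structure}]
Call a vertex \emph{big} if its degree exceeds $n^{1/3}$, and \emph{small} otherwise. There are $O(n^{2/3})$ big vertices. Give a small vertex $w$ with $\ell(w)$ big neighbours the weight
\[\mu(w)=\tfrac12\big(d_G(w)+\ell(w)\big).\]
Each edge with a small end contributes exactly $1$ to the total weight, so the total is at most $e(G)$.

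Say that $v\ne w$ is \emph{far} from the small vertex $w$ if $v$ and $w$ are non-adjacent and have no small common neighbour. All but $O(n^{2/3})$ vertices are far from $w$. For any such $v$ there is an embedding $\phi$ of $F$ in $G+wv$, and some edge $ab$ has $\phi(a)=w$ and $\phi(b)=v$. The common neighbours of $a$ and $b$ are sent to big vertices. Therefore, by (a),
\[\mu(w)\ge\tfrac12\big(d_F(a)-1+\lambda(ab)\big)\ge\tfrac{139}2.\]
Summing over $w$ proves the lower bound on $e(G)$.

Call a small vertex $w$ \emph{good} if $\mu(w)=\frac{139}2$, and \emph{bad} otherwise. If $w$ is good then, for any choice of $v$ and $\phi$, the edge $ab$ is the bridge, $d_G(w)=123$ and $\ell(w)=16$. Thus the set $S(w)$ of big neighbours of $w$ is $\phi(X)$, and $w$ and its small neighbours form a $108$-clique $T(w)$, the image of $P_1$ or $P_2$. It follows that $S(w)=S(v)$ when $w$ and $v$ are good and far from each other.

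Let $\beta$ be the sum of $\mu(w)-\frac{139}{2}$ over all bad $w$, so that $\beta\le(\frac1{300}+o(1))n$. Each term is at least $\frac12$. Hence there are at most $2\beta$ bad vertices, their total weight is at most $140\beta$, and they have at most $280\beta$ neighbours in all. Since $282\beta\le(0.94+o(1))n$, at least $n/20$ vertices are good and have no bad neighbour.

In particular, given two good vertices we can find a good vertex far from both. So $S(w)$ is the same set $S$ for all good $w$. If $w$ is good and has no bad neighbour, then every $w'\in T(w)$ is good. Its $107$ small neighbours must be the other vertices of $T(w)$, so its neighbourhood is $(S\cup T(w))\setminus\{w'\}$. Two such cliques $T(w)$ are equal or disjoint, and there are at least $n/2160$ of them. Choose any four.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:graph-partition}]
Take any vertex $z\notin S$. Choose $j$ with $z\notin T_j$, and a vertex $w\in T_j$. Then $zw$ is not an edge, and all common neighbours of $z$ and $w$ lie in $S$. By (a), an embedding of $F$ in $G+zw$ must send the bridge to $zw$ and $X$ onto $S$. So $S$ is a clique, $z$ is adjacent to all of $S$, and $z$ lies in a $108$-clique of $G-S$.

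It remains to show that distinct $108$-cliques $K$ and $K'$ of $G-S$ are disjoint. Suppose that $|K\cap K'|=t\ge1$. If $t\le37$, then $K'\setminus K$ has at least $71$ vertices, and so $K\cup K'$ contains $B_1$. If $t>37$, choose a $35$-set $I\subseteq K\cap K'$ and a $37$-set $I'\subseteq K'\setminus I$ that is not contained in $K$. At least $108-35-36=37$ vertices of $K$ lie outside $I\cup I'$, and so $K\cup K'$ contains $B_2$.

In either case $G-S$ contains some $B_i$. This copy avoids $T_1,\dots,T_4$, because it is connected and the $T_j$ are components of $G-S$ with fewer vertices than $B_i$. Send $Z\setminus Q_i$ to $S$, send $B_i$ to this copy, and send the other components in (c) to different sets $T_j$. Every vertex of $S$ is adjacent to all other vertices of $G$, so this embeds $F$ in $G$, a contradiction.
\end{proof}
This completes the proof of Theorem \ref{thm:graphs}.
\end{proof}

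\section{A Counterexample in Every Higher Uniformity}\label{sec:hypergraphs}

For an $(r-1)$-set $W$ in an $r$-graph, let $N(W)$ be the set of vertices that complete $W$ to an edge, and let $d(W)=|N(W)|$ be the \emph{codegree} of $W$. We write $W+y$ for $W\cup\{y\}$ and $W-w$ for $W\setminus\{w\}$.

The argument of Section \ref{sec:graphs} does not carry over directly, because we cannot show that \emph{every} $r$-set meeting $S$ is an edge. We can show this for sets with at most one vertex outside $S$ and the typical cliques. We therefore build $F$ so that the part detecting overlapping cliques is attached to the rest at just one vertex, $x_1$.

\begin{theorem}\label{thm:hypergraphs}
Let $r\ge3$, $k=4r$ and $c=r+(r-1)(k-1)/2$. There are an $r$-graph $F$ and a constant $\eps>0$ such that, for large $n$,
\begin{align*}
\sat(F,n)&=(c+o(1))\tbinom{n}{r-1} &&\text{if } n\equiv r \pmod{k},\\
\sat(F,n)&>(c+\eps)\tbinom{n}{r-1} &&\text{otherwise.}
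\end{align*}
In particular, $\sat(F,n)/n^{r-1}$ does not converge.
\end{theorem}

\begin{proof}
Put $D=6r^4$ and $M=\binom n{r-1}$. Let $R$ consist of disjoint $k$-sets $P_0,P_1,\dots,P_D$ and one further vertex $x_1$. Choose distinct $x_2,\dots,x_r\in P_0$, choose $v_i\in P_i$ for $1\le i\le r$, and put
\[X=\{x_1,\dots,x_r\},\qquad e^*=\{v_1,\dots,v_r\}.\]
For $j=1,2$, let $C_j$ consist of $x_1$ and $2r$ new vertices, and let $Z_j$ consist of $D$ new vertices. Note that $|C_1\cup C_2|=k+1$.

A pair of vertices is \emph{marked} if it lies inside some $P_i$, lies inside some $C_j$, or has the form $x_jv_i$. The $r$-graph $F$ has vertex set $R\cup C_1\cup C_2\cup Z_1\cup Z_2$ and the following edges:
\begin{enumerate}[i)]
\item the \emph{bridge} $e^*$;
\item every $r$-subset of $R$ that contains a marked pair;
\item for $j=1,2$, every $r$-subset of $C_j\cup Z_j$ with at least two vertices in $C_j$.
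\end{enumerate}
The set $X$ is an edge, since it contains $x_2x_3$. Also $e^*+x$ spans a $K_{r+1}^{(r)}$ for each $x\in X$. We need two more properties.
\begin{enumerate}[(a)]
\item Every edge $f\neq e^*$ has an $(r-1)$-subset of codegree greater than $D$.
\item Every edge $f\ne e^*$ lies in at least $r+1$ copies of $K_{r+1}^{(r)}$.
\end{enumerate}
For (a), take any $(r-1)$-subset of $f$ containing a marked pair. For (b), if $f$ has two vertices in some $P_i$ or $C_j$, then adding any other vertex of that set gives a $K_{r+1}^{(r)}$. Otherwise $f\subseteq R$ contains a pair $x_jv_i$, and we may take $j=1$ if $x_1\in f$. A third vertex $u$ of $f$ then lies in some $P_l$. For each $y\in P_l\setminus f$, the set $f+y$ contains the disjoint marked pairs $x_jv_i$ and $uy$, so it spans a $K_{r+1}^{(r)}$.

We begin with the upper bound. Let $n\equiv r\pmod k$ be large, and partition $n$ vertices into an $r$-set $S$ and \emph{blocks} of size $k$. Let the edges of $H$ be the $r$-sets that meet $S$ or have two vertices in one block. Then
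\[e(H)\le r\tbinom{n-1}{r-1}+\tfrac{(k-1)n}{2}\tbinom{n-2}{r-2}=(c+o(1))M.\]
A missing edge of $H$ meets $r$ different blocks. Once it is added, send $X$ to $S$, and send $P_1,\dots,P_r$ to these blocks so that $e^*$ goes to the new edge. Send each of $P_0\setminus X$, $P_{r+1},\dots,P_D$ and $(C_1\cup C_2)-x_1$ into a further block, and send $Z_1\cup Z_2$ to any unused vertices. The image of each marked pair meets $S$ or lies in a block, so this is an embedding of $F$.

To see that $H$ is $F$-free, suppose that $\phi$ embeds $F$ in $H$, and let $\Sigma=\phi^{-1}(S)$. A marked pair disjoint from $\Sigma$ must be sent into one block. Indeed, there is a set of $D$ vertices of $F$, any $r-2$ of which complete the pair to an edge. If the pair met two blocks then, as $D>r+(r-1)k$, we could choose these $r-2$ vertices with images in $r-2$ further blocks, and the resulting edge would be sent to a non-edge. So, in the graph of marked pairs with $\Sigma$ deleted, every component is sent into one block. There are now three cases, since $|\Sigma|\le r$.
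\begin{itemize}
\item If $\Sigma=X$, then $P_1,\dots,P_r$ fill $r$ different blocks, and $\phi(e^*)$ is not an edge.
\item If $\Sigma=e^*$, then the $k+1$ vertices of $C_1\cup C_2$ lie in one component.
\item Otherwise some $x_j$ and some $v_i$ lie outside $\Sigma$. Their component contains $P_i\setminus\Sigma$, and also $P_0\setminus\Sigma$ or $(C_1\cup C_2)\setminus\Sigma$. It therefore has at least $2k-r>k$ vertices.
\end{itemize}
Each case is impossible. Hence $H$ is $F$-saturated and $\sat(F,n)\le(c+o(1))M$.

Now let $\eps>0$ be small in terms of $r$, let $n$ be any large integer, and suppose that $G$ is an $F$-saturated $r$-graph on $n$ vertices with $e(G)\le(c+\eps)M$. From here on, $N$ and $d$ refer to $G$. We make two claims.

\begin{claim}\label{claim:hyper-structure}
We have $e(G)\ge(c-o(1))M$. Moreover, there are disjoint vertex sets $S,T_1,\dots,T_{4D}$, with $|S|=r$ and $|T_i|=k$, and vertices $w_i\in T_i$, with the following property. Let $I$ be a set of $r-1$ indices, and put $W_I=\{w_i:i\in I\}$ and $T_I=\bigcup_{i\in I}T_i$. If $W=W_I$, or if $W=W_I-w_i+y$ with $i\in I$ and $y\in T_i$, then
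\begin{equation}\label{eq:nbhd}
N(W)=(S\cup T_I)\setminus W.
\end{equation}
\end{claim}

\begin{claim}\label{claim:hyper-partition}
The set $V(G)\setminus S$ can be partitioned into $k$-sets.
\end{claim}

As in Section \ref{sec:graphs}, the first claim matches the upper bound and the second forces $n\equiv r\pmod k$. So it remains to prove them.

\begin{proof}[Proof of Claim \ref{claim:hyper-structure}]
Call an $(r-1)$-set $W$ \emph{big} if $d(W)>\sqrt n$, and \emph{light} if $d(W)<D$. There are at most $re(G)/\sqrt n=o(M)$ big sets. For $W$ not big and $y\in N(W)$, define
\[J(W,y)=\{w\in W: W-w+y\text{ is not big}\},\qquad \mu(W)=\sum_{y\in N(W)}\frac1{1+|J(W,y)|}.\]
In other words, each edge shares a unit of weight equally among its $(r-1)$-subsets that are not big, if it has any. The total weight is thus at most $e(G)$.

Say that a vertex $v$ is \emph{suitable} for a light set $W$ if
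\begin{enumerate}[(S1)]
\item $v\notin W\cup N(W)$;
\item $v\notin N(W-w+y)$ whenever $y\in N(W)$ and $w\in J(W,y)$; and
\item all $(r-1)$-subsets of $W+v$ are light.
\end{enumerate}
For each light $W$, only $O(\sqrt n)$ vertices fail (S1) or (S2).

Suppose that $v$ is suitable for $W$, and let $\phi$ embed $F$ in $G$ with the edge $W+v$ added. By (a) and (S3), we have $\phi(e^*)=W+v$. If $y\in\phi(X)$, then $W+y$ and all the sets $W-w+y+v$ with $w\in W$ are edges of $G$, so $J(W,y)=\emptyset$ by (S2). If $w=\phi(v_i)\in W$ and $y\in\phi(P_i)-w$, then $W+y$ and all the sets $W-w'+y+v$ with $w'\in W-w$ are edges of $G$, so $J(W,y)\subseteq\{w\}$. Therefore
\[\mu(W)\ge r+\tfrac12(r-1)(k-1)=c.\]
Any further vertex in $N(W)$ increases $\mu(W)$ by at least $1/r$, and so does any strict inclusion $J(W,y)\subsetneq\{w\}$ above. Hence either $\mu(W)=c$ or $\mu(W)\ge c+1/r$.

Call $W$ \emph{good} if it is light, has a suitable vertex and has $\mu(W)=c$. Call all other $(r-1)$-sets \emph{bad}. For good $W$ and $w\in W$, put
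\begin{align*}
S(W)&=\{y\in N(W):J(W,y)=\emptyset\},\\
T(W,w)&=\{w\}\cup\{y\in N(W):J(W,y)=\{w\}\}.
\end{align*}
The equality case shows that $d(W)=r+(r-1)(k-1)$ and that, for every suitable $v$ and every $\phi$ as above,
\begin{equation}\label{eq:determined}
\phi(X)=S(W),\qquad \phi(P_i)=T(W,\phi(v_i))\quad\text{whenever }\phi(v_i)\in W.
\end{equation}

We next show that few sets are bad. Let $b$ be the number of bad sets, let $b_0$ be the number of bad sets that are light and have a suitable vertex, and let $h$ be the number of sets that are not light. A light set with no suitable vertex fails (S3) for at least $n/2$ vertices $v\notin W$. At most $hnr$ pairs $(W,v)$ with $v\notin W$ fail (S3), so there are at most $2rh$ such light sets. Thus $b\le b_0+(2r+1)h$.

Let $\nu$ be the total weight of the bad sets that are not big. A set that is neither light nor big has weight at least $D/r$, and $D/r\ge(2r+1)(c+1/r)$ because $c+1/r\le2r^2$. Hence
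\[\nu\ge\left(c+\tfrac1r\right)b_0+\tfrac Dr\,\big(h-o(M)\big)\ge\left(c+\tfrac1r\right)b-o(M),\]
and so
\[(c+\eps)M\ge e(G)\ge c(M-b)+\nu\ge cM+\tfrac br-o(M).\]
This proves the lower bound on $e(G)$. It also gives $b\le(r\eps+o(1))M$ and $\nu\le\eps M+cb$.

The \emph{partners} of a good set $W$ are the sets $W-w+y$ with $w\in W$ and $y\in T(W,w)-w$. The edge $W+y$ has exactly two $(r-1)$-subsets that are not big, namely $W$ and this partner, and gives weight $\frac12$ to each. So at most $2\nu$ good sets have a bad partner. In total, at most $(\kappa\eps+o(1))M$ sets are bad or have a bad partner, where $\kappa$ depends only on $r$.

Choose a set $\Omega=\{w_1,\dots,w_{4D}\}$ of $4D$ vertices uniformly at random. If $\eps$ is small enough then, with probability at least $1/2$, every $(r-1)$-subset of $\Omega$ is good and has only good partners. The probability that some light $W\subseteq\Omega$ and some $v\in\Omega\setminus W$ fail (S1) or (S2) is $O(n^{-1/2})$. We can therefore fix $\Omega$ so that each $(r-1)$-set $W\subseteq\Omega$ is good, has only good partners, and has every vertex of $\Omega\setminus W$ suitable for it.

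If two such sets $W$ and $W'$ differ in one vertex, then we can apply \eqref{eq:determined} to both with the same embedding $\phi$, obtained by adding the edge $W\cup W'$. This gives $S(W)=S(W')$, and $T(W,w)=T(W',w)$ for $w\in W\cap W'$. Changing one vertex at a time, we see that $S=S(W)$ does not depend on $W$, and that $T_i=T(W,w_i)$ does not depend on $W\ni w_i$. These sets are pairwise disjoint, since any two vertices of $\Omega$ lie in a common $W$. They satisfy \eqref{eq:nbhd} for $W=W_I$.

Finally, let $W=W_I-w_i+y$ with $y\in T_i-w_i$. This is a partner of $W_I$, so it is good and $d(W)=r+(r-1)(k-1)$. Let $\phi$ be an embedding obtained from $W_I$ and a suitable vertex. For each $y'\in(S\cup T_I)\setminus W$, the set $W+y'$ lies in $\phi(R)$, is not the added edge, and contains the image of a marked pair. (If $y'\in S$, pair it with a vertex of $W_I-w_i$, which exists as $r\ge3$.) So $N(W)\supseteq(S\cup T_I)\setminus W$. The two sides have the same size, which proves \eqref{eq:nbhd}.
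\end{proof}

\begin{proof}[Proof of Claim \ref{claim:hyper-partition}]
Take any vertex $z\notin S$ and any set $I$ of $r-1$ indices with $z\notin T_I$. By \eqref{eq:nbhd}, $W_I+z$ is not an edge. Let $\phi=\phi_{z,I}$ embed $F$ in $G$ with this edge added. We first show that
\begin{equation}\label{eq:rigid}
\phi(e^*)=W_I+z,\qquad\phi(X)=S,\qquad\phi(P_j)=T_i\quad\text{whenever }\phi(v_j)=w_i\in W_I.
\end{equation}
Suppose that a vertex $y$ extends the added edge to a $K_{r+1}^{(r)}$. Then $y\in N(W_I)$. If $y\in T_i$ with $i\in I$, then $z\in N(W_I-w_i+y)$, contrary to \eqref{eq:nbhd}. So $y\in S$. By (b), the added edge must be $\phi(e^*)$, and then $\phi(X)=S$. Now let $\phi(v_j)=w_i\in W_I$ and $y\in\phi(P_j)-w_i$. Then $y\in N(W_I)\setminus S$, so $y\in T_l$ for some $l\in I$. If $l\ne i$, then $W_I-w_l+y+z$ contains $w_i$ and $y$ and so is an edge of $G$, again contrary to \eqref{eq:nbhd}. Hence $\phi(P_j)\subseteq T_i$, and \eqref{eq:rigid} follows.

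This supplies all the edges at $S$ that we need:
\begin{itemize}
\item[$(*)$] Let $z\notin S$, and let $g$ be an $r$-subset of $S\cup\{z\}\cup\bigcup_{i:\,z\notin T_i}T_i$. If $g$ meets $S$, or has two vertices in one $T_i$, then $g$ is an edge of $G$.
\end{itemize}
The set $S$ itself is an edge, being an image of $X$. If $g$ has two vertices in one $T_i$, then we can choose $I$ with $z\notin T_I$ and $g\subseteq S\cup T_I\cup\{z\}$. So $g$ lies in $\phi_{z,I}(R)$ and contains the image of a marked pair. In the remaining case, $g$ meets $S$, is not $S$, and has at most one vertex in each $T_i$. Let $u=z$ if $z\in g$, and let $u$ be any vertex of $g\setminus S$ otherwise. We can choose $I$ with $u\notin T_I$ and $g\subseteq S\cup T_I\cup\{u\}$. Then $g$ lies in $\phi_{u,I}(R)$ and contains the image of a pair $x_jv_i$. In neither case is $g$ the added edge, so $(*)$ holds.

For each $z\notin S$, fix one embedding $\phi=\phi_{z,I}$. Let $R(z)=\phi(R)$, and let $P(z)$ be the set $\phi(P_j)$ that contains $z$. Then $P(z)$ is a $k$-set disjoint from $S$, and every $r$-subset of $R(z)$ with at least two vertices in $P(z)$ is an edge of $G$. It suffices to show that any two of the sets $P(z)$ are equal or disjoint.

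Suppose that $P(z)\ne P(z')$ and $u\in P(z)\cap P(z')$. Choose a $(2r+1)$-set $C_2'\subseteq P(z')$ containing $u$ and a vertex outside $P(z)$. Then $|P(z)\setminus C_2'|\ge k-2r=2r$, so there is a $(2r+1)$-set $C_1'\subseteq P(z)$ with $C_1'\cap C_2'=\{u\}$. Since $|R|>(D+1)k$, we can choose disjoint $D$-sets $Z_1'\subseteq R(z)$ and $Z_2'\subseteq R(z')$ that avoid $S\cup C_1'\cup C_2'$. The four sets $C_j'$ and $Z_j'$ contain $2D+k+1$ vertices, so at least $D+1$ of the sets $T_i$ avoid them.

Now send $e^*$ to $S$, $x_1$ to $u$, $C_j$ to $C_j'$ and $Z_j$ to $Z_j'$. Send the sets $P_i\setminus e^*$, for $0\le i\le D$, into different sets $T_l$ that avoid all the $C_j'$ and $Z_j'$. Edges of type (iii) go to edges of $G$ by the choice of $C_j'$ and $Z_j'$. Every other edge of $F$ lies in $R$, and either meets $e^*$ or has two vertices in some $P_i\setminus e^*$. It therefore goes to an edge of $G$ by $(*)$, applied to the vertex $u$. We have embedded $F$ in $G$, a contradiction.
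\end{proof}
This completes the proof of Theorem \ref{thm:hypergraphs}.
\end{proof}

\section{The Full Gap with Three Forbidden Graphs}\label{sec:three}

Our last result modifies the family of four $r$-graphs in \cite{Beh18}. We keep its graph with a bridge edge, and use a pendant edge on a slightly smaller clique to saturate all other missing edges at once. A windmill then controls how cliques can meet.

\begin{theorem}\label{thm:three}
For every $r\ge3$ there is a family $\family$ of three $r$-graphs such that
\[\sat(\family,n)=\begin{cases}O(n)&\text{if } r^2\mid n,\\ \Omega(n^{r-1})&\text{if } r^2\nmid n.\end{cases}\]
\end{theorem}

\begin{proof}
Put $k=r^2$ and $a=k-r+3$. Let $\family$ consist of the following $r$-graphs.
\begin{itemize}
\item[$A$:] $r$ disjoint copies of $K_k^{(r)}$, with an extra edge containing one vertex from each.
\item[$B$:] a $K_a^{(r)}$, with an extra edge containing exactly two of its vertices.
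\item[$C$:] a vertex $v$ and $r$ disjoint $r$-sets, called \emph{blades}, each forming a $K_{r+1}^{(r)}$ with $v$.
\end{itemize}
All three are connected and have more than $k$ vertices.

If $k\mid n$, take $n/k$ disjoint copies of $K_k^{(r)}$. This $r$-graph contains no member of $\family$. A new edge meeting $r$ different cliques creates $A$. Any other new edge meets some clique in $j$ vertices with $2\le j\le r-1$. Discarding $j-2$ of these from the clique leaves at least $a$ vertices, so the edge creates $B$. Thus $\sat(\family,n)=O(n)$.

Now let $k\nmid n$, and let $G$ be $\family$-saturated on $n$ vertices. Call two vertices \emph{close} if they lie in a common $K_a^{(r)}$ of $G$.

\begin{claim}\label{claim:three-disjoint}
Distinct copies of $K_k^{(r)}$ in $G$ are disjoint.
\end{claim}

\begin{claim}\label{claim:three-close}
Each vertex is close to fewer than $2k$ others.
\end{claim}

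By Claim \ref{claim:three-disjoint}, some vertex $z$ lies in no $K_k^{(r)}$. By Claim \ref{claim:three-close}, all but $O(n^{r-2})$ of the $(r-1)$-sets $W$ avoid $z$ and are such that no two vertices of $W+z$ are close. Take such a $W$. If $W+z$ is not an edge, then adding it creates a member of $\family$. It cannot be the extra edge of $A$ or $B$, by the choice of $z$ and $W$, so it lies in a new $K_{r+1}^{(r)}$. Whether or not $W+z$ is an edge, then, $W$ lies in an edge of $G$. This gives $e(G)\ge\frac1r\binom n{r-1}-O(n^{r-2})$, as required.

\begin{proof}[Proof of Claim \ref{claim:three-disjoint}]
Suppose that distinct $k$-cliques $K$ and $K'$ share a vertex $v$. Choose a blade in $K'-v$ containing a vertex outside $K$. At least $(k-1)-(r-1)=r(r-1)$ vertices of $K-v$ are unused, and they give $r-1$ more blades. So $G$ contains $C$, a contradiction.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim:three-close}]
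Suppose that $v$ is close to at least $2k$ vertices, and fix an $a$-clique $K$ containing $v$. We choose $r-2$ disjoint blades at $v$ in turn, each with a vertex outside $K$. Before each choice the earlier blades cover at most $r(r-3)$ vertices, so some unused $y\notin K$ is close to $v$. An $a$-clique containing $v$ and $y$ has at least $a-2-r(r-3)=2r+1$ other unused vertices, and so contains a new blade through $y$. At the end, at least $a-1-(r-2)(r-1)=2r$ vertices of $K-v$ are unused. They give two more blades, and again $G$ contains $C$.
\end{proof}
This completes the proof of Theorem \ref{thm:three}.
\end{proof}

\section{Some Open Problems}\label{sec:problems}

The saturation numbers in Theorems \ref{thm:graphs} and \ref{thm:hypergraphs} have order $n^{r-1}$ for all large $n$, while Theorem \ref{thm:three} needs three graphs. So we have not settled the following question from \cite{Beh18}.

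\begin{question}[Behague]
For $r\ge3$, is there a single $r$-graph $F$ with $\sat(F,n)=O(n)$ along one infinite sequence of $n$ and $\sat(F,n)=\Omega(n^{r-1})$ along another?
\end{question}

Our method finds the set $S$ by comparing leading constants, which is not possible when the orders of magnitude differ. We do not know the answer for a family of two $r$-graphs either.

For graphs, our lower bound on the oscillation is very small, and we have not determined $\sat(F,n)$ asymptotically outside the class $n\equiv16\pmod{108}$.

\begin{question}
Over graphs $F$ with $\liminf\sat(F,n)/n>0$, can the ratio of $\limsup\sat(F,n)/n$ to $\liminf\sat(F,n)/n$ be arbitrarily large?
\end{question}

Finally, the irregularity in all our examples comes from divisibility. This suggests a weaker form of Conjecture \ref{conj:tuza}.

\begin{question}
Does every graph $F$ have a period $k$ such that $\sat(F,n)/n$ converges along each residue class modulo $k$?
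\end{question}

\end{document}
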